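\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ok}{{\otimes k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hs}[1]{\lVert #1\rVert_2}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{\bfseries Sharp Parallel Repetition for Projection Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a projection game $G$ has value at most $\rho$, then its $k$-fold parallel repetition satisfies
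\[
\val(G^\ok)\le \min\Big\{\frac{2\rho}{1+\rho^2},\ 1-\frac34(1-\rho)^2\Big\}^{k/2}.
\]
This improves the bound $\big(2\sqrt\rho/(1+\rho)\big)^{k/2}$ of Dinur and Steurer for every $0<\rho<1$. For games of small value it gives $(2\rho)^{k/2}$ in place of $(4\rho)^{k/4}$. For games of value $1-\eps$ it gives $(1-3\eps^2/8)^k$ in place of $(1-\eps^2/16)^k$.

We construct games showing that the exponent $1/2$ and the constants $2$ and $3/8$ are all optimal, and that for every $\rho$ the base of the exponential is within $4\%$ of optimal.

The method extends to entangled players. For the entangled value of projection games we obtain the bounds $(1-\Omega(\eps^2))^k$ and $\rho^{(1/2-o(1))k}$, independently of the alphabet. Again both exponents are optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

In a \emph{projection game} $G$, a referee draws an edge $e=(u,v,\pi)$ from a known finite distribution. Here $u\in U$ and $v\in V$ are questions, and $\pi$ is a partial map from an alphabet $\Sigma$ to itself. Alice sees only $u$ and answers $\alpha\in\Sigma$. Bob sees only $v$ and answers $\beta\in\Sigma$. They win if $\pi(\beta)=\alpha$. The \emph{value} $\val(G)$ is their best winning probability. In the \emph{parallel repetition} $G^\ok$, each player receives the questions of $k$ independent edges at once, and the players have to win on all of them.

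Raz \cite{Raz98} proved that $\val(G^\ok)$ decays exponentially when $\val(G)<1$. Rao \cite{Rao11}, building on Holenstein \cite{Hol09}, showed that for projection games the rate does not depend on the alphabet. To our knowledge, the best bound in terms of the value alone has been that of Dinur and Steurer \cite{DS14}:
\begin{equation}\label{eq:DS}
\val(G)\le\rho\quad\Longrightarrow\quad \val(G^\ok)\le\Big(\frac{2\sqrt\rho}{1+\rho}\Big)^{k/2}.
\end{equation}
For $\rho=1-\eps$, the rate $\Theta(\eps^2)$ in \eqref{eq:DS} has the right order \cite{Raz11}. This leaves open the right constant in that regime, and the right power of $\rho$ when $\rho$ is small. We answer both questions.

\subsection{Our Contribution}

Throughout the paper, let
\[
\Psi(\rho)=\min\Big\{\frac{2\rho}{1+\rho^2},\ 1-\frac34(1-\rho)^2\Big\},\qquad 0\le\rho\le1 .
\]
Both terms are increasing and concave on $[0,1]$, and hence so is $\Psi$.

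\begin{theorem}[Parallel Repetition Bound]\label{thm:main}
Every projection game $G$ with $\val(G)\le\rho$ satisfies, for all $k\ge1$,
\[
\val(G^\ok)\le\Psi(\rho)^{k/2}.
\]
\end{theorem}

The first term of $\Psi$ already gives \eqref{eq:DS} with $\rho^2$ in place of $\rho$. At the two ends of the range the theorem reads as follows.

\begin{corollary}[Small value]\label{cor:small}
If $G$ is a projection game with $\val(G)\le\rho$, then $\val(G^\ok)\le(2\rho)^{k/2}$.
\end{corollary}

\begin{corollary}[High value]\label{cor:high}
If $G$ is a projection game with $\val(G)\le1-\eps$, then $\val(G^\ok)\le(1-\frac38\eps^2)^k$.
\end{corollary}

\paragraph{Tightness.}
Let $\val_\infty(G)=\lim_k\val(G^\ok)^{1/k}$. The limit exists by supermultiplicativity. The best possible base in a bound like \eqref{eq:DS} is
\[
\Lambda(\rho)=\sup\{\val_\infty(G): G\text{ is a projection game with }\val(G)\le\rho\}.
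\]

\begin{theorem}[Tightness]\label{thm:tight}
For all $0<\rho<1$,
\[
\sqrt{\rho(2-\rho)}\le\Lambda(\rho)\le\sqrt{\Psi(\rho)}<1.04\sqrt{\rho(2-\rho)} .
\]
Moreover, $\Lambda(\rho)=(1+o(1))\sqrt{2\rho}$ as $\rho\to0$, and $\Lambda(1-\eps)=1-(\frac38+o(1))\eps^2$ as $\eps\to0$.
\end{theorem}

The lower bound in the display equals $\sqrt{1-\eps^2}$ at $\rho=1-\eps$, which is the expression in Cheeger's inequality. One might guess that it is the truth. The last statement of the theorem shows that it is not.

\paragraph{Entangled games.}
Let $\val^*(G)$ be the supremum of the winning probability when the players may share a finite-dimensional quantum state. Dinur, Steurer and Vidick \cite{DSV15} proved $\val^*(G^\ok)\le(1-\Omega(\eps^{12}))^k$ for projection games with $\val^*(G)\le1-\eps$. We reduce the exponent $12$ to $2$, and we also cover games of small value.

\begin{theorem}[Entangled projection games]\label{thm:ent}
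There is an absolute constant $C$ such that every projection game $G$ with $\val^*(G)\le\rho$, where $0<\rho<1$, satisfies
\[
\val^*(G^\ok)\le\min\Big\{C\rho\log^6(2/\rho),\ 1-\frac{(1-\rho)^2}{200}\Big\}^{k/2}.
\]
\end{theorem}

The games that give the lower bound $\sqrt{\rho(2-\rho)}$ also have entangled value at most $\rho$. So neither the power of $\rho$ nor the power of $1-\rho$ can be improved.

\subsection{High Level Proof Overview}

We use the relaxation $\val_+$ of \cite{DS14}, in which Bob assigns a nonnegative vector $h(v,\beta)$ to each answer. It satisfies $\val(G^\ok)\le\val_+(G)^k$, so the task is to round $h$ to a strategy. Dinur and Steurer round in a symmetrized game played by two copies of Bob. For small values, they obtain a strategy of value about $\val_+(G)^4/4$. We round in $G$ itself and obtain about $\val_+(G)^2/2$.

To do so, we give Alice the vectors $Gh(u,\cdot)$, normalized separately for each question. Each player then has a probability distribution on the coordinates of the vectors. They use shared exponential clocks to select a coordinate, and each samples an answer from that coordinate.

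There are two ways to lose: the players may select different coordinates, or Alice's coordinate may be spread over many answers. Either one alone can square the value. The main point is that a single application of Cauchy--Schwarz pays for both. What remains is to bound the mean absolute difference of two independent copies of a random variable by its second moment. The uniform distribution is extremal for this, and it gives the constant $3/8$.

For the lower bounds, the players receive noisy copies of a list of $N$ numbers and must point to the same entry. To get the constant $3/8$ we use uniform noise, and we have to show that no strategy does better than pointing to the largest admissible entry. In the limit of small noise this becomes a minimal partition problem, which we solve by a calibration.

\subsection{Related work}

The relaxation and its behavior under products are due to \cite{DS14}, and the matrix version follows \cite{DSV15}. We include the short proofs. Our contribution is the rounding and the matching examples. Ambainis \cite{Amb26} recently used the same relaxation to compute $\val_\infty$ for the CHSH game. Braverman and Garg \cite{BG15} extended small-value repetition to general games, where the rate must depend on the alphabet. Stronger bounds are known for expanding games \cite{RR12,DS14} and for fortified games \cite{Mos14}.

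Exponential clocks were used for rounding by Buchbinder, Naor and Schwartz \cite{BNS13}. The formula for their agreement probability appears in Moulton and Jiang \cite{MJ18}; see also \cite{LA21}. Bavarian et al.\ \cite{BGH20} proved that correlated sampling is optimal in terms of total variation distance. The relevant distance for us is Hellinger distance.

Our strategies for repeated games follow Raz \cite{Raz11} and Barak et al.\ \cite{BHH08}; see also \cite{Ste10}. The calibration is of the paired kind introduced by Lawlor and Morgan \cite{LM94}.

For entangled \emph{unique} games, a quadratic rate was proved in \cite{KRT10}, and strong parallel repetition was ruled out in \cite{KR10}. For general entangled games, exponential decay was recently proved by OpenAI. Song \cite{Son26} improved the rate to $\Omega(\eps^3/\log|\Sigma|)$ by sharpening the quantum correlated sampling of \cite{DSV15}; see Jain \cite{Jai26} for this history and another proof. We are not aware of an earlier quadratic rate for all entangled projection games. Our use of spectral thresholds and of Connes' inequality \cite{Con76} is in the spirit of these samplers and of Vidick \cite{Vid22}.

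\subsection{Organization}

Section~\ref{sec:tech} sets up the relaxation and the sampling procedure. Section~\ref{sec:approx} proves Theorem~\ref{thm:main}. Sections~\ref{sec:tight} and~\ref{sec:ent} prove Theorems~\ref{thm:tight} and~\ref{thm:ent}.

\section{Technique}\label{sec:tech}

\subsection{Games and vector assignments}

We discard questions of probability zero. A sum involving $\pi(\beta)$ ranges over those $\beta$ for which it is defined. We write $\hs\cdot$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix.

A \emph{vector assignment} is a map $h\colon V\times\Sigma\to\R_+^\Omega$, with $\Omega$ finite, such that $\hs{\sum_\beta h(v,\beta)}\le1$ for all $v$. A \emph{matrix assignment} is defined in the same way, with positive semidefinite (psd) matrices of a common size in place of nonnegative vectors. In both cases let
\[
Gh(u,\alpha)=\E_{(v,\pi)\mid u}\ \sum_{\beta:\,\pi(\beta)=\alpha}h(v,\beta),
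\qquad
\norm{Gh}^2=\E_u\sum_\alpha\hs{Gh(u,\alpha)}^2 .
\]
Let $\val_+(G)$ and $\val_+^*(G)$ be the suprema of $\norm{Gh}$ over vector assignments and over matrix assignments, respectively.

Call $h$ \emph{full} if $\hs{\sum_\beta h(v,\beta)}=1$ for all $v$. We can make any assignment full by adding one coordinate, or one $1\times1$ diagonal block. This does not decrease $\norm{Gh}$, so it suffices to consider full assignments.

\subsection{Playing games in parallel}

\begin{lemma}[\cite{DS14,DSV15}]\label{lem:mult}
Every projection game satisfies $\val(G^\ok)\le\val_+(G)^k$ and $\val^*(G^\ok)\le\val^*_+(G)^k$.
\end{lemma}

\begin{proof}
A deterministic strategy for Bob is a vector assignment $h$ with $|\Omega|=1$. Alice's best response wins with probability $\E_u\max_\alpha Gh(u,\alpha)\le\norm{Gh}$. Hence $\val\le\val_+$.

Next, take an entangled strategy with measurements $A_{u,\alpha}$ and $B_{v,\beta}$. We may assume that the state is $\sum_i\sqrt{\sigma_{ii}}\,e_i\otimes e_i$ for a diagonal density matrix $\sigma$. Put
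\[
f(u,\alpha)=\sigma^{1/4}A_{u,\alpha}^{\mathsf T}\sigma^{1/4},\qquad h(v,\beta)=\sigma^{1/4}B_{v,\beta}\,\sigma^{1/4}.
\]
Then $h$ is a matrix assignment, and $\sum_\alpha\hs{f(u,\alpha)}^2\le\hs{\sum_\alpha f(u,\alpha)}^2=1$. The winning probability is $\E_u\sum_\alpha\ip{f(u,\alpha),Gh(u,\alpha)}\le\norm{Gh}$. Hence $\val^*\le\val_+^*$.

It remains to show that both relaxations are submultiplicative. Let $h$ be a vector assignment for $G\otimes G'$. Write $h_{v,\beta}(v',\beta')=h((v,v'),(\beta,\beta'))$, and let
\[
\tilde h(v,\beta)=\bigoplus_{u',\alpha'}\sqrt{\Pr[u']}\;(G'h_{v,\beta})(u',\alpha').
\]
Then $\norm{(G\otimes G')h}=\norm{G\tilde h}$. For each $v$, the map $\sum_\beta h_{v,\beta}$ is a vector assignment for $G'$. Therefore $\hs{\sum_\beta\tilde h(v,\beta)}=\norm{G'\sum_\beta h_{v,\beta}}\le\val_+(G')$, and so $\norm{G\tilde h}\le\val_+(G)\val_+(G')$. The same proof applies to matrix assignments.
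\end{proof}

\subsection{Vectors for Alice}

\begin{lemma}\label{lem:alice}
For every vector (matrix) assignment $h$ there are nonnegative vectors (psd matrices) $f(u,\alpha)$ such that $\sum_\alpha\hs{f(u,\alpha)}^2=1$ for every $u$, and
\[
\norm{Gh}^2\le\E_e r_e^2,\qquad\text{where}\quad r_e=\sum_\beta\ip{f(u,\pi(\beta)),h(v,\beta)}\quad\text{for }e=(u,v,\pi).
\]
\end{lemma}

\begin{proof}
Let $r(u)^2=\sum_\alpha\hs{Gh(u,\alpha)}^2$ and $f(u,\alpha)=Gh(u,\alpha)/r(u)$. If $r(u)=0$, take any normalized $f(u,\cdot)$. Then $\E_{e\mid u}r_e=r(u)$, so $\norm{Gh}^2=\E_ur(u)^2\le\E_er_e^2$.
\end{proof}

\subsection{Exponential clocks}

Let $(E_\omega)_{\omega\in\Omega}$ be independent exponential random variables of mean $1$, shared by the players. A player who holds a distribution $F$ on $\Omega$ \emph{selects} the point $\omega$ in its support that minimizes $E_\omega/F(\omega)$.

\begin{lemma}[\cite{MJ18}]\label{lem:clocks}
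Suppose the players hold $F$ and $H$, and $F(\omega)H(\omega)>0$. Then both select $\omega$ with probability
\[
p(\omega)=\frac{F(\omega)H(\omega)}{\sum_{\omega'}\max\{F(\omega')H(\omega),\,H(\omega')F(\omega)\}}\ \ge\ \tfrac12\min\{F(\omega),H(\omega)\}.
\]
\end{lemma}

\begin{proof}
Let $c_{\omega'}=\max\{F(\omega')/F(\omega),H(\omega')/H(\omega)\}$. Up to ties, both select $\omega$ exactly when $E_{\omega'}>c_{\omega'}E_\omega$ for all $\omega'\ne\omega$. This has probability $1/\sum_{\omega'}c_{\omega'}$. For the inequality, bound each maximum by a sum.
\end{proof}

We set $p(\omega)=0$ when $F(\omega)H(\omega)=0$.

\section{Approximation Bound --- Proof of Theorem~\ref*{thm:main}}\label{sec:approx}

By Lemma~\ref{lem:mult} and the monotonicity of $\Psi$, Theorem~\ref{thm:main} is a consequence of the following.

\begin{theorem}[Approximation]\label{thm:approx}
Every projection game satisfies $\val_+(G)^2\le\Psi(\val(G))$.
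\end{theorem}

Corollaries~\ref{cor:small} and~\ref{cor:high} follow from $\Psi(\rho)\le2\rho$ and $\sqrt{1-x}\le1-x/2$.

\subsection{Rounding}

We use the following inequality, which is proved in the next subsection.

\begin{lemma}\label{lem:two}
Let $F,H$ be distributions on $\Omega$, let $p$ be as in Lemma~\ref{lem:clocks}, and let $t\colon\Omega\to[0,1]$. Then
\[
\Big(\sum_\omega\sqrt{t(\omega)F(\omega)H(\omega)}\Big)^2\le\Psi\Big(\sum_\omega p(\omega)t(\omega)\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $h$ be a full vector assignment, and take $f$ from Lemma~\ref{lem:alice}. Define distributions on $\Omega$ by
\[
F_u(\omega)=\sum_\alpha f(u,\alpha)_\omega^2,\qquad H_v(\omega)=\Big(\sum_\beta h(v,\beta)_\omega\Big)^2 .
\]
Using shared clocks, Alice selects $\omega$ from $F_u$, and answers $\alpha$ with probability $f(u,\alpha)_\omega^2/F_u(\omega)$. Bob selects $\omega'$ from $H_v$, and answers $\beta$ with probability $h(v,\beta)_{\omega'}/\sqrt{H_v(\omega')}$.

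Fix an edge $e=(u,v,\pi)$. Given that both players select $\omega$, they win with probability
\[
t(\omega)=\sum_\beta\frac{h(v,\beta)_\omega}{\sqrt{H_v(\omega)}}\cdot\frac{f(u,\pi(\beta))_\omega^2}{F_u(\omega)} .
\]
Set $t(\omega)=0$ if a denominator vanishes. The players win on $e$ with probability at least $s_e=\sum_\omega p(\omega)t(\omega)$, so $\E_es_e\le\val(G)$. On the other hand, Cauchy--Schwarz over $\beta$ gives
\[
\sum_\beta h(v,\beta)_\omega\, f(u,\pi(\beta))_\omega\le\sqrt{t(\omega)F_u(\omega)H_v(\omega)} .
\]
Summing over $\omega$ and applying Lemma~\ref{lem:two}, we get $r_e^2\le\Psi(s_e)$. Since $\Psi$ is concave and increasing,
\[
\norm{Gh}^2\le\E_er_e^2\le\E_e\Psi(s_e)\le\Psi(\val(G)).\qedhere
\]
\end{proof}

\subsection{Some inequalities}

For distributions $F,H$ on $\Omega$, let
\[
\kappa=\sum_\omega\sqrt{F(\omega)H(\omega)},\qquad
D=\frac12\sum_{\omega,\omega'}\big|F(\omega)H(\omega')-H(\omega)F(\omega')\big| .
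\]

\begin{lemma}\label{lem:D}
We have $D^2\le1-\kappa^4$ and $D^2\le\frac43(1-\kappa^2)$.
\end{lemma}

\begin{proof}
Let $P=F\otimes H$ and $Q=H\otimes F$, so that $\sum\sqrt{PQ}=\kappa^2$. By Cauchy--Schwarz,
\[
D^2\le\tfrac14\sum\big(\sqrt P-\sqrt Q\big)^2\cdot\sum\big(\sqrt P+\sqrt Q\big)^2=1-\kappa^4 .
\]

For the second bound, draw $\omega$ from $M=(F+H)/2$ and let $y=\frac{H(\omega)-F(\omega)}{H(\omega)+F(\omega)}$. Let $y',y''$ be independent copies of $y$. Since $F=M(1-y)$ and $H=M(1+y)$, we have
\[
D=\E|y-y'|\qquad\text{and}\qquad\kappa^2=\Big(\E\sqrt{1-y^2}\Big)^2\le1-\E y^2 .
\]
It remains to show $(\E|y-y'|)^2\le\frac43\E y^2$, which is a classical inequality \cite{Pla47}. Let $g(y)=\E_{y'}\sgn(y-y')$. Then $\E|y-y'|=2\E\,y\,g(y)$ and $\E g(y)^2=\E\sgn(y-y')\sgn(y-y'')$. For any three numbers, the three cyclic shifts of the last product add up to at most $1$. Hence $\E g(y)^2\le\frac13$, and Cauchy--Schwarz gives the claim.
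\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $R=(\sum\sqrt{tFH})^2$ and $s=\sum pt\in[0,1]$. By Cauchy--Schwarz and Lemma~\ref{lem:clocks},
\begin{equation}\label{eq:key}
R\le s\sum_{\omega:\,p(\omega)>0}\frac{F(\omega)H(\omega)}{p(\omega)}
\le s\sum_{\omega,\omega'}\max\{F(\omega')H(\omega),H(\omega')F(\omega)\}=s(1+D).
\end{equation}
Also $R\le\kappa^2$, so Lemma~\ref{lem:D} gives $D^2\le1-R^2$ and $D^2\le\frac43(1-R)$.

We first show $R\le2s/(1+s^2)$. This is clear if $R\le s$. Otherwise \eqref{eq:key} gives $(R-s)^2\le s^2(1-R^2)$, that is, $R^2(1+s^2)\le2Rs$.

We next show $R\le1-\frac34(1-s)^2$. If $D\le1-s$, then \eqref{eq:key} gives $R\le1-(1-s)^2$. If $D>1-s$, then $R\le1-\frac34D^2\le1-\frac34(1-s)^2$.
\end{proof}

\section{Tightness --- Proof of Theorem~\ref*{thm:tight}}\label{sec:tight}

We prove two lower bounds.

\begin{lemma}\label{lem:lb1}
For all $0<\rho<1$ and $\eta>0$ there is a projection game with $\val(G)\le\val^*(G)\le\rho$ and $\val_\infty(G)\ge\sqrt{\rho(2-\rho)}-\eta$.
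\end{lemma}

\begin{lemma}\label{lem:lb2}
As $\eps\to0$, we have $\Lambda(1-\eps)\ge1-(\frac38+o(1))\eps^2$.
\end{lemma}

Let us first derive Theorem~\ref{thm:tight}. Theorem~\ref{thm:main} gives $\Lambda\le\sqrt\Psi$. The minimum of $(1+\rho^2)(2-\rho)$ on $[0,1]$ is $50/27$, attained at $\rho=1/3$. Hence $\Psi(\rho)\le\frac{27}{25}\rho(2-\rho)$, and $\sqrt{27/25}<1.04$. The remaining claims follow from the two lemmas and Corollaries~\ref{cor:small} and~\ref{cor:high}.

\subsection{Selection games}

In a \emph{selection game} the two players have the same question set, and the distribution of $(u,v)$ is symmetric. Each question has a set of \emph{allowed} labels. The players win if they answer the same label and it is allowed for both. This is a projection game.

\begin{lemma}\label{lem:select}
Let $G$ be a selection game. For each question $v$, let $F_v$ be either a distribution on its allowed labels or identically zero. Then
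\[
\val_\infty(G)\ge\kappa:=\E_{(u,v)}\sum_\omega\sqrt{F_u(\omega)F_v(\omega)} .
\]
\end{lemma}

\begin{proof}
Assume $\kappa>0$. In $G^\ok$, let the players select their answers from $F=\bigotimes_iF_{u_i}$ and $H=\bigotimes_iF_{v_i}$ using shared clocks. A player who holds the zero function answers arbitrarily. By Lemma~\ref{lem:clocks}, they win with probability at least
\[
\tfrac12\E\sum_{\vec\omega}\min\{F(\vec\omega),H(\vec\omega)\}=\tfrac12\kappa^k\,\E e^{-|S_k|/2}.
\]
Here $S_k$ is a sum of $k$ independent copies of $\ln(F_u(\omega)/F_v(\omega))$, where $(u,v,\omega)$ has probability $\Pr[u,v]\sqrt{F_u(\omega)F_v(\omega)}/\kappa$. The summands are bounded and symmetric, so $\E|S_k|=O(\sqrt k)$. By Jensen's inequality, $\val(G^\ok)\ge\kappa^ke^{-O(\sqrt k)}$.
\end{proof}

\subsection{A lower bound for every value}

\begin{proof}[Proof of Lemma~\ref{lem:lb1}]
Let $q=\rho/(2-\rho)$, and let $T,N$ be large integers. Consider a random pair $(a,b)$ which, for each $j=0,\dots,T$, equals $(j,j+1)$ with probability $cq^j$ and $(j+1,j)$ with probability $cq^j$. Here $c$ is the normalizing constant. For $1\le j\le T$,
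\[
\Pr[b=j+1\mid a=j]=\frac{q^j}{q^j+q^{j-1}}=\frac\rho2 .
\]
The referee draws $N$ independent such pairs $(u_i,v_i)$, and sends $u$ to Alice and $v$ to Bob. A label $i\in\{1,\dots,N\}$ is allowed for $u$ if $1\le u_i\le T$.

In any strategy, entangled or not, Alice's answer is independent of $v$ given $u$. So the probability that she answers an allowed label $i$ with $v_i=u_i+1$ is at most $\rho/2$. Likewise, Bob answers an allowed label $i$ with $u_i=v_i+1$ with probability at most $\rho/2$. When they win, one of these two events occurs. Hence $\val^*(G)\le\rho$.

Let $w(j)=q^{-j}$ for $1\le j\le T$, and $w(0)=w(T+1)=0$. Let $F_u(i)$ be proportional to $w(u_i)$, with $F_u=0$ if no label is allowed. By the law of large numbers and bounded convergence, as $N\to\infty$ the quantity $\kappa$ in Lemma~\ref{lem:select} tends to
\[
\frac{\E\sqrt{w(a)w(b)}}{\E w(a)}=\frac{2c(T-1)q^{-1/2}}{cT(1+q^{-1})}=\Big(1-\frac1T\Big)\sqrt{\rho(2-\rho)} .\qedhere
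\]
\end{proof}

\subsection{The constant $3/8$}

We now prove Lemma~\ref{lem:lb2}. Fix $0<\eta<1/2$.

\paragraph{Construction.}
For large $T$ there is a smooth $\psi\ge0$, compactly supported in $(0,T)$, with $\int\psi^2=1$ and $\int(\psi')^2\le\eta$. Let $\T=\R/(T+1)\mathbb Z$. Let $m$ be a smooth positive probability density on $\T$ that equals $ce^{-x}$ on $[0,T]$, for some $c>0$. Put $\phi(x)=c^{-1/2}e^{x/2}\psi(x)$, extended by zero to $\T$. Under $m$,
\[
\E\phi^2=1,\qquad\E(\phi')^2=\int(\psi/2+\psi')^2\le\tfrac14+\eta .
\]
Let $\mu=m^{\otimes N}$ on $\T^N$, and let $R(x)=\frac1N\sum_i\phi(x_i)^2$. Take a smooth $\theta\ge0$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Define
\[
\Phi(x)=\Big(\theta(R(x)),\frac{\phi(x_1)}{\sqrt N},\dots,\frac{\phi(x_N)}{\sqrt N}\Big),
\qquad \xi=(\xi_0,\dots,\xi_N)=\frac{\Phi}{\hs\Phi}.
\]
Since $\hs\Phi^2=\theta(R)^2+R\ge\frac14$, the map $\xi$ is smooth, and
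\[
\sum_j\hs{\partial_j\xi}^2\le\frac{\sum_j\hs{\partial_j\Phi}^2}{\hs\Phi^2}
=\frac{\frac1N\sum_j\phi'(x_j)^2+O(1/N)}{\theta(R)^2+R}.
\]
The right-hand side is bounded uniformly in $N$, and it tends in probability to $\E(\phi')^2$. Also $R\to1$ in probability. We can therefore fix $N$ so that
\begin{equation}\label{eq:N}
\E_\mu\sum_j\hs{\partial_j\xi}^2\le\tfrac14+2\eta,\qquad\mu\{R\le\tfrac34\}\le\eta .
\end{equation}
For the rest of this section, implied constants may depend on all these choices.

For $\delta>0$, the selection game $G_\delta$ is defined as follows. Partition $\T^N$ into finitely many boxes of diameter at most $\delta^2$, and identify each box with its center. The referee draws $z\sim\mu$ and an independent uniform $\ell\in[-1,1]^N$. Alice receives the box containing $z^-=z-\delta\ell/2$, and Bob receives the box containing $z^+=z+\delta\ell/2$. A label $i\in\{0,\dots,N\}$ is allowed for a box $v$ if $\xi_i(v)>0$.

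\paragraph{The repeated game.}
Apply Lemma~\ref{lem:select} with $F_v(i)=\xi_i(v)^2$. We have $\xi(v)-\xi(u)=\delta\sum_j\ell_j\partial_j\xi(z)+O(\delta^2)$ and $\E\ell_j^2=\frac13$. By \eqref{eq:N},
\begin{equation}\label{eq:rep}
\val_\infty(G_\delta)\ge1-\tfrac12\E\hs{\xi(v)-\xi(u)}^2\ge1-\frac{1+8\eta}{24}\,\delta^2-O(\delta^3).
\end{equation}

\paragraph{The single game.}
We claim that
\begin{equation}\label{eq:single}
\liminf_{\delta\to0}\frac{1-\val(G_\delta)}{\delta}\ge\frac{1-\eta}{3}.
\end{equation}
Given this, take $\delta=3\eps/(1-2\eta)$. For all small $\eps$ we get $\val(G_\delta)\le1-\eps$, while \eqref{eq:rep} gives
\[
\val_\infty(G_\delta)\ge1-\frac38\cdot\frac{1+8\eta}{(1-2\eta)^2}\,\eps^2-O(\eps^3).
\]
Since $\eta$ is arbitrary, Lemma~\ref{lem:lb2} follows.

To prove \eqref{eq:single} we use three standard facts \cite[Theorems 3.23, 3.59 and 4.17]{AFP00}. Write $\mathcal H$ for $(N-1)$-dimensional Hausdorff measure.
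\begin{enumerate}
\item A sequence of smooth functions on $\T^N$ that is bounded in $L^1$, together with its gradients, has a subsequence converging in $L^1$ to a function of bounded variation.
\item If $1_A$ has bounded variation, then its distributional gradient is $n\,d\mathcal H$ restricted to the reduced boundary $\partial^*\!A$, where $n$ is the inner unit normal.
\item If finitely many such sets partition $\T^N$, then $\mathcal H$-almost every point of their reduced boundaries lies on exactly two of them, and the two normals there are opposite.
\end{enumerate}

\begin{proof}[Proof of \eqref{eq:single}]
Take a sequence $\delta\to0$ along which $(1-\val(G_\delta))/\delta\to\lambda<\infty$. Every question has an allowed label, so there are optimal deterministic strategies that use only allowed labels. View them as functions $a_\delta,b_\delta$ from $\T^N$ to the standard basis $\{e_0,\dots,e_N\}$. Then
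\[
1-\val(G_\delta)=\Pr[a_\delta(z^-)\ne b_\delta(z^+)].
\]

\emph{Step 1: the strategies converge to a partition.}
Since the density $\mu$ is bounded below, $\E_\ell\norm{b_\delta(\cdot+\delta\ell)-a_\delta}_{L^1}=O(\delta)$. Let $J$ be a smooth probability density supported in $(-1,1)^N$, and let $c_\delta(x)=\int J(\ell)\,b_\delta(x+\delta\ell)\,d\ell$. Then $\norm{c_\delta-a_\delta}_{L^1}=O(\delta)$. As $\int\partial_jJ=0$, the derivatives
\[
\partial_jc_\delta(x)=-\frac1\delta\int\partial_jJ(\ell)\big(b_\delta(x+\delta\ell)-a_\delta(x)\big)\,d\ell
\]
are bounded in $L^1$. By Fact 1, along a subsequence $a_\delta$ converges in $L^1$ to $\sum_i1_{A_i}e_i$, where $A_0,\dots,A_N$ partition $\T^N$ and each $1_{A_i}$ has bounded variation. Translation is continuous in $L^1$, so $b_\delta$ has the same limit.

For small $\delta$, a box that allows a label $i\ge1$ lies in $\{x_i\in[0,T]\}$, and a box that allows the label $0$ lies in $\{R\le\frac34\}$. Therefore, up to null sets,
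\begin{equation}\label{eq:support}
A_i\subseteq\{x_i\in[0,T]\}\quad(i\ge1),\qquad\mu(A_0)\le\eta .
\end{equation}

\emph{Step 2: the loss bounds the perimeter.}
Let $g=(a_\delta+b_\delta)/2$. By the triangle inequality,
\[
\sum_i|g_i(z^+)-g_i(z^-)|\le1[a_\delta(z^-)\ne b_\delta(z^+)]+1[a_\delta(z^+)\ne b_\delta(z^-)].
\]
Both events on the right have probability $1-\val(G_\delta)$. For fixed $\ell$, the function $z\mapsto(g_i(z^+)-g_i(z^-))/\delta$ converges as a distribution to the derivative of $1_{A_i}$ in direction $\ell$.

Let $n^i$ be the inner normal of $A_i$, let $d\sigma=\mu\,d\mathcal H$, and let $\Gamma_{ij}=\partial^*\!A_i\cap\partial^*\!A_j$. Lower semicontinuity of total variation, Fatou's lemma, and Facts 2 and 3 give
\begin{equation}\label{eq:per}
\lambda\ge\frac12\sum_i\int_{\partial^*\!A_i}\E_\ell|\ip{n^i,\ell}|\,d\sigma
=\sum_{i>j}\int_{\Gamma_{ij}}\E_\ell|\ip{n^i,\ell}|\,d\sigma .
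\end{equation}

\emph{Step 3: calibration.}
For distinct $i,j\ge1$ we have $\E[\sgn(\ell_i-\ell_j)\mid\ell_i]=\ell_i$. So, almost everywhere on $\Gamma_{ij}$,
\[
\E_\ell|\ip{n^i,\ell}|\ge\E_\ell\ip{n^i,\ell}\sgn(\ell_i-\ell_j)=\tfrac13(n^i_i-n^i_j)=\tfrac13(n^i_i+n^j_j).
\]
On $\Gamma_{i0}$ we use $\E_\ell|\ip{n^i,\ell}|\ge\E_\ell\ip{n^i,\ell}\ell_i=\frac13n^i_i$. Substituting into \eqref{eq:per} and integrating by parts,
\[
3\lambda\ge\sum_{i\ge1}\int_{\partial^*\!A_i}n^i_i\,d\sigma
=-\sum_{i\ge1}\int_{A_i}\partial_i\mu\,dx=\sum_{i\ge1}\mu(A_i)\ge1-\eta .
\]
The last two steps use \eqref{eq:support} and the identity $m'=-m$ on $[0,T]$.
\end{proof}

\section{Entangled Games --- Proof of Theorem~\ref*{thm:ent}}\label{sec:ent}

Assume $\val^*(G)\le\rho$. Let $h$ be a full matrix assignment of size $n\times n$, and take $f$ from Lemma~\ref{lem:alice}. By Lemma~\ref{lem:mult}, it suffices to prove the two bounds
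\begin{equation}\label{eq:goal}
\E_er_e^2\le1-\frac{(1-\rho)^2}{200}\qquad\text{and}\qquad\E_er_e^2\le O\big(\rho\log^6(2/\rho)\big).
\end{equation}
We suppress the questions from the notation. Alice knows $Y_\alpha=f(u,\alpha)$ and $Z=(\sum_\alpha Y_\alpha^2)^{1/2}$. Bob knows $X_\beta=h(v,\beta)$ and $X=\sum_\beta X_\beta$. For the analysis of an edge, let $\bar X_\alpha=\sum_{\pi(\beta)=\alpha}X_\beta$ and $r=r_e=\sum_\alpha\Tr(Y_\alpha\bar X_\alpha)$. The square root is operator monotone, so $Y_\alpha\preceq Z$. Thus
\begin{equation}\label{eq:basic}
\hs Z=\hs X=1,\qquad Y_\alpha\preceq Z,\qquad\sum_\alpha\bar X_\alpha\preceq X,\qquad 0\le r\le\Tr(ZX)\le1 .
\end{equation}

\subsection{Combining partial measurements}

A \emph{partial measurement} is a family of psd matrices whose sum is at most $I$. The next lemma is a form of the quantum correlated sampling of \cite{DSV15}.

\begin{lemma}\label{lem:qsample}
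Let $(w_j)$ be finitely many positive weights. For each $j$, suppose Alice has a partial measurement $(M_{j,\alpha})_\alpha$ depending on $u$, and Bob has a partial measurement $(N_{j,\beta})_\beta$ depending on $v$. Suppose that $\sum_{j,\alpha}w_j\Tr M_{j,\alpha}\le1$ and $\sum_{j,\beta}w_j\Tr N_{j,\beta}\le1$ for all questions. Let
\[
S_e=\sum_{j,\beta}w_j\Tr(M_{j,\pi(\beta)}N_{j,\beta}).
\]
Then $\E_eS_e\le2\rho$ and $1-\rho\le2\E_e(1-S_e)$.
\end{lemma}

\begin{proof}
The players run many independent trials. In each, they share a maximally entangled state of dimension $n$ and an index $j$, drawn with probability $w_j/w$, where $w=\sum_jw_j$. Alice measures $(M_{j,\alpha})$ and Bob measures $(N_{j,\beta}^{\mathsf T})$, each with an extra outcome ``pass''. Each player answers with their first outcome that is not a pass.

On the edge $e$, a trial yields a winning pair with probability $S_e/(wn)$. It yields an outcome for at least one player with probability at most $(2-S_e)/(wn)$, and $S_e\le1$. As the number of trials grows, we obtain $\rho\ge\E_e\frac{S_e}{2-S_e}$. Finally, $\frac S{2-S}\ge\max\{S/2,\,1-2(1-S)\}$ for $S\in[0,1]$.
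\end{proof}

\subsection{High value}

Let $\chi_\tau(x)=\sgn(x)\,1[x^2>\tau]$. We need a version of Connes' inequality \cite{Con76}.

\begin{lemma}\label{lem:connes}
Hermitian matrices $K,K'$ satisfy
\[
\int_0^\infty\hs{\chi_\tau(K)-\chi_\tau(K')}^2\,d\tau\le\hs{K-K'}\big(\hs K+\hs{K'}\big).
\]
\end{lemma}

\begin{proof}
Let $x_a$ and $y_b$ be the eigenvalues of $K$ and $K'$, and let $m_{ab}$ be the squared modulus of the inner product of the corresponding unit eigenvectors. For every real function $\varphi$,
\[
\hs{\varphi(K)-\varphi(K')}^2=\sum_{a,b}m_{ab}\big(\varphi(x_a)-\varphi(y_b)\big)^2 .
\]
For reals with $|y|\le|x|$, the integral $\int_0^\infty(\chi_\tau(x)-\chi_\tau(y))^2d\tau$ is $x^2-y^2$ if $xy\ge0$, and $x^2+3y^2$ otherwise. In both cases it is at most $|x-y|(|x|+|y|)$. Now apply Cauchy--Schwarz with the weights $m_{ab}$.
\end{proof}

\paragraph{The measurements.}
Let $A_\alpha=Z^{-1}Y_\alpha^2Z^{-1}$, with the inverse taken on the range of $Z$. Let $B_\beta=2\int_0^\infty e^{-tX}X_\beta e^{-tX}\,dt$. These psd families sum to the projections onto the ranges of $Z$ and $X$. Complete each to a measurement by adding the projection onto the kernel to one outcome. Then
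\[
ZA_\alpha Z=Y_\alpha^2,\qquad XB_\beta+B_\beta X=2X_\beta .
\]
Fix an edge, and let $\bar B_\alpha=\sum_{\pi(\beta)=\alpha}B_\beta$. Add an outcome $\bot$ with $A_\bot=Y_\bot=0$ and $\bar B_\bot=I-\sum_{\alpha\in\Sigma}\bar B_\alpha$. For a matrix $K$, define
\[
\loss(K)=\sum_{\alpha\ne\alpha'}\hs{A_\alpha^{1/2}K\bar B_{\alpha'}^{1/2}}^2=\hs K^2-\sum_\alpha\Tr(A_\alpha K\bar B_\alpha K^*).
\]
This is a nonnegative quadratic form, bounded by $\hs K^2$. By Cauchy--Schwarz,
\[
r^2=\Big(\operatorname{Re}\sum_\alpha\Tr(Y_\alpha X\bar B_\alpha)\Big)^2
\le\sum_\alpha\Tr(Y_\alpha^2\bar B_\alpha)\cdot\sum_\alpha\Tr(X^2\bar B_\alpha)=1-\loss(Z).
\]

\paragraph{Thresholding.}
Let $P_\tau=\chi_\tau(Z)$ and $Q_\tau=\chi_\tau(X)$. These are projections, and $\int\Tr P_\tau\,d\tau=\int\Tr Q_\tau\,d\tau=1$. By Lemma~\ref{lem:connes} and \eqref{eq:basic},
\begin{equation}\label{eq:PQ}
\int\hs{P_\tau(I-Q_\tau)}^2d\tau=\frac12\int\hs{P_\tau-Q_\tau}^2d\tau\le\hs{Z-X}\le\sqrt{2(1-r^2)} .
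\end{equation}
We claim that also
\begin{equation}\label{eq:lossP}
\int\loss(P_\tau)\,d\tau\le\sqrt{2\loss(Z)}\le\sqrt{2(1-r^2)} .
\end{equation}
To see this, consider the isometries $J_A=\sum_\alpha A_\alpha^{1/2}\otimes e_\alpha$ and $J_B=\sum_\alpha\bar B_\alpha^{1/2}\otimes e_\alpha$. For Hermitian $K$ let
\[
\widehat K=\begin{pmatrix}0&J_AKJ_B^*\\J_BKJ_A^*&0\end{pmatrix}.
\]
The map $K\mapsto\widehat K$ commutes with odd powers, and hence with the odd function $\chi_\tau$. Choose independent random signs $s_\alpha$, and let $\Theta$ act as $s_\alpha$ on $\mathbb C^n\otimes e_\alpha$ in both summands. Then $\E\hs{\Theta\widehat K\Theta-\widehat K}^2=4\loss(K)$. Apply Lemma~\ref{lem:connes} to $\Theta\widehat Z\Theta$ and $\widehat Z$, which both have norm $\sqrt2$. We get
\[
4\int\loss(P_\tau)\,d\tau\le2\sqrt2\,\E\hs{\Theta\widehat Z\Theta-\widehat Z}\le4\sqrt{2\loss(Z)},
\]
which is \eqref{eq:lossP}.

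\paragraph{The strategy.}
Apply Lemma~\ref{lem:qsample} to the partial measurements $(P_\tau A_\alpha P_\tau)_\alpha$ and $(Q_\tau B_\beta Q_\tau)_\beta$, with $\tau\in(0,1)$ weighted by Lebesgue measure. Over all questions they change at only finitely many $\tau$, so the index set can be taken finite. We have
\begin{align*}
1-S_e&=\int\Big(\hs{P_\tau}^2-\hs{P_\tau Q_\tau}^2+\loss(P_\tau Q_\tau)\Big)d\tau\\
&\le\int\Big(3\hs{P_\tau(I-Q_\tau)}^2+2\loss(P_\tau)\Big)d\tau\ \le\ 5\sqrt{2(1-r_e^2)} .
\end{align*}
The second step writes $P_\tau Q_\tau=P_\tau-P_\tau(I-Q_\tau)$, and the third uses \eqref{eq:PQ} and \eqref{eq:lossP}. By Lemma~\ref{lem:qsample} and Jensen's inequality, $1-\rho\le10\sqrt{2(1-\E_er_e^2)}$. This is the first bound in \eqref{eq:goal}.

\subsection{Small value}

We now split $Z$ and $X$ into dyadic scales. Let $P_i$ and $Q_j$ be the spectral projections of $Z$ onto $(2^{i-1},2^i]$ and of $X$ onto $(2^{j-1},2^j]$. Only finitely many are nonzero. Since $\hs Z=\hs X=1$,
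\begin{equation}\label{eq:dyadic}
\sum_i4^i\Tr P_i\le4,\qquad\sum_j4^j\Tr Q_j\le4,\qquad\sum_{i,j}4^{\max(i,j)}\Tr(P_iQ_j)\le8 .
\end{equation}
Fix an edge. For integers $d,j$, consider the tuples of matrices
\[
\zeta_{d,j}=\big(Y_\alpha^{1/2}P_{j+d}Q_j\bar X_\alpha^{1/2}\big)_\alpha,\qquad\zeta_d=\sum_j\zeta_{d,j},
\]
as vectors in a Hilbert--Schmidt direct sum. The ranges of $Y_\alpha$ and $\bar X_\alpha$ lie in those of $Z$ and $X$, so $r=\hs{\sum_d\zeta_d}^2$. Let $L=\lceil\log_2(2/\rho)\rceil$.

\paragraph{Large offsets are negligible.}
Let $W=\sum_jP_{j+d}Q_j$. By \eqref{eq:basic} and \eqref{eq:dyadic},
\begin{equation}\label{eq:offset}
\hs{\zeta_d}^2\le\Tr(ZWXW^*)\le\sum_j2^{2j+d}\Tr(P_{j+d}Q_j)\le8\cdot2^{-|d|}.
\end{equation}

\paragraph{Distant scales are nearly orthogonal.}
For $m\ge1$,
\[
\hs{Q_j\bar X_\alpha Q_{j-m}}^2\le\Tr(Q_j\bar X_\alpha)\,\norm{Q_{j-m}\bar X_\alpha Q_{j-m}}_{\mathrm{op}}\le2^{j-m}\Tr(Q_j\bar X_\alpha).
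\]
By \eqref{eq:dyadic}, the sum of these quantities over $j$ and $\alpha$ is at most $4\cdot2^{-m}$. The matrices $P_{j+d}Q_j\bar X_\alpha Q_{j-m}P_{j-m+d}$ are orthogonal for different $j$, and $\sum_\alpha\hs{Y_\alpha}^2=1$. So Cauchy--Schwarz gives
\[
\Big|\sum_j\ip{\zeta_{d,j-m},\zeta_{d,j}}\Big|
=\Big|\sum_\alpha\Tr\Big(Y_\alpha\sum_jP_{j+d}Q_j\bar X_\alpha Q_{j-m}P_{j-m+d}\Big)\Big|\le2\cdot2^{-m/2}.
\]
The left-hand side is also at most $T_d:=\sum_j\hs{\zeta_{d,j}}^2$. Using the first bound for $m>L$ and the second for $m\le L$, we obtain
\begin{equation}\label{eq:scales}
\hs{\zeta_d}^2\le(2L+1)T_d+O(2^{-L/2}).
\end{equation}

\paragraph{A strategy for each offset.}
Fix $d$, write $i=j+d$, and let
\[
M_{j,\alpha}=4^{-i}P_iY_\alpha^2P_i,\qquad N_{j,\beta}=2^{-j}Q_jX_\beta Q_j,\qquad w_j=4^{\min(i,j)-1}.
\]
We have $\sum_\alpha M_{j,\alpha}\preceq P_i$ and $\sum_\beta N_{j,\beta}\preceq Q_j$. By \eqref{eq:dyadic}, Lemma~\ref{lem:qsample} applies. Denote its quantity $S_e$ by $S_{e,d}$, so that $\E_eS_{e,d}\le2\rho$.

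Put $K_{j,\alpha}=Q_j\bar X_\alpha Q_j$. Since $(P_iY_\alpha P_i)^2\preceq P_iY_\alpha^2P_i$, Cauchy--Schwarz gives
\[
\Tr(P_iY_\alpha P_iK_{j,\alpha})^2\le\Tr(P_iY_\alpha^2P_iK_{j,\alpha})\cdot\Tr(P_iK_{j,\alpha}),
\]
where the square on the left is that of the trace. The traces on the left add up to $T_d$. Moreover $\sum_\alpha\Tr(P_iK_{j,\alpha})\le2^j\Tr(P_iQ_j)$. Applying Cauchy--Schwarz over $j$ and $\alpha$, and then \eqref{eq:dyadic},
\begin{equation}\label{eq:Td}
T_d^2\le S_{e,d}\sum_j\frac{4^i2^j}{w_j}\cdot2^j\Tr(P_iQ_j)=4S_{e,d}\sum_j4^{\max(i,j)}\Tr(P_iQ_j)\le32\,S_{e,d}.
\end{equation}

\paragraph{Conclusion.}
By \eqref{eq:offset}, $\sqrt{r_e}\le\sum_{|d|\le L}\hs{\zeta_d}+O(2^{-L/2})$. Take fourth powers and use \eqref{eq:scales} and \eqref{eq:Td}:
\[
r_e^2\le O(L^3)\sum_{|d|\le L}\big(L^2S_{e,d}+2^{-L}\big).
\]
Averaging over edges gives $\E_er_e^2\le O(L^6\rho)$. This is the second bound in \eqref{eq:goal}, and Theorem~\ref{thm:ent} follows.\qed

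\section{Conclusions}

We determined the optimal rate of parallel repetition for projection games asymptotically at both ends of the range of values. For a fixed intermediate value $\rho$, we know $\Lambda(\rho)$ only to within $4\%$. Closing this gap seems to require knowing whether exponential clocks remain optimal when the noise is not small, where our calibration does not apply.

For entangled games, we do not know whether the logarithmic factor in Theorem~\ref{thm:ent} is needed, and we have not optimized the constant $200$. Our results do not address games with general constraints, where the dependence on $\eps$ is known to lie between $\eps^2$ and $\eps^3$.

\begin{thebibliography}{BHH+08}
\addcontentsline{toc}{section}{References}

\bibitem[Amb26]{Amb26} A. Ambainis. Optimal bounds on the classical value of the repeated CHSH game. arXiv:2608.16439, 2026.

\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco, D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

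\bibitem[BHH+08]{BHH08} B. Barak, M. Hardt, I. Haviv, A. Rao, O. Regev, D. Steurer. Rounding parallel repetitions of unique games. FOCS 2008.

\bibitem[BGH+20]{BGH20} M. Bavarian, B. Ghazi, E. Haramaty, P. Kamath, R. Rivest, M. Sudan. Optimality of correlated sampling strategies. \emph{Theory of Computing} 16, 2020.

\bibitem[BG15]{BG15} M. Braverman, A. Garg. Small value parallel repetition for general games. STOC 2015.

\bibitem[BNS13]{BNS13} N. Buchbinder, J. Naor, R. Schwartz. Simplex partitioning via exponential clocks and the multiway cut problem. STOC 2013.

\bibitem[Con76]{Con76} A. Connes. Classification of injective factors. \emph{Annals of Mathematics} 104, 1976.

\bibitem[DS14]{DS14} I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014. arXiv:1305.1979.

\bibitem[DSV15]{DSV15} I. Dinur, D. Steurer, T. Vidick. A parallel repetition theorem for entangled projection games. \emph{Computational Complexity} 24, 2015.

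\bibitem[Hol09]{Hol09} T. Holenstein. Parallel repetition: simplification and the no-signaling case. \emph{Theory of Computing} 5, 2009.

\bibitem[Jai26]{Jai26} R. Jain. Parallel repetition for entangled games via conditional relative entropy. arXiv:2610.21410, 2026.

\bibitem[KR10]{KR10} J. Kempe, O. Regev. No strong parallel repetition with entangled and non-signaling provers. CCC 2010.

\bibitem[KRT10]{KRT10} J. Kempe, O. Regev, B. Toner. Unique games with entangled provers are easy. \emph{SIAM Journal on Computing} 39, 2010.

\bibitem[LM94]{LM94} G. Lawlor, F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific Journal of Mathematics} 166, 1994.

\bibitem[LA21]{LA21} C. T. Li, V. Anantharam. A unified framework for one-shot achievability via the Poisson matching lemma. \emph{IEEE Transactions on Information Theory} 67, 2021.

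\bibitem[Mos14]{Mos14} D. Moshkovitz. Parallel repetition from fortification. FOCS 2014.

\bibitem[MJ18]{MJ18} R. Moulton, Y. Jiang. Maximally consistent sampling and the Jaccard index of probability distributions. arXiv:1809.04052, 2018.

\bibitem[Pla47]{Pla47} R. L. Plackett. Limits of the ratio of mean range to standard deviation. \emph{Biometrika} 34, 1947.

\bibitem[Rao11]{Rao11} A. Rao. Parallel repetition in projection games and a concentration bound. \emph{SIAM Journal on Computing} 40, 2011.

\bibitem[Raz98]{Raz98} R. Raz. A parallel repetition theorem. \emph{SIAM Journal on Computing} 27, 1998.

\bibitem[Raz11]{Raz11} R. Raz. A counterexample to strong parallel repetition. \emph{SIAM Journal on Computing} 40, 2011.

\bibitem[RR12]{RR12} R. Raz, R. Rosen. A strong parallel repetition theorem for projection games on expanders. CCC 2012.

\bibitem[Son26]{Son26} Song. Parallel repetition for entangled games with gap exponent three. Preprint, 2026, as described in \cite{Jai26}.

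\bibitem[Ste10]{Ste10} D. Steurer. Improved rounding for parallel repeated unique games. APPROX--RANDOM 2010.

\bibitem[Vid22]{Vid22} T. Vidick. Almost synchronous quantum correlations. \emph{Journal of Mathematical Physics} 63, 2022.

\end{thebibliography}
\end{document}
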